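\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\He}{\mathbf{H}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\proj}{\operatorname{proj}}

\title{The curvature criterion is sharp for every building}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cosine matrix criterion for vanishing of cohomology is necessary as well as sufficient for chamber-transitive groups on thick, locally finite, $2$-spherical buildings. As a consequence, we determine which split Kac--Moody groups over finite fields have property (T).
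\end{abstract}

\section{Introduction}

Garland's method \cite{Garland} derives vanishing of group cohomology from spectral gaps in the links of a simplicial complex. Dymara and Januszkiewicz \cite{DJ} recast it in terms of angles between subspaces and applied it to BN-pair groups of any $2$-spherical type, assuming a thickness exponential in the dimension. For property (T), this bound was lowered by Ershov and Jaikin-Zapirain \cite{EJ} and by Kassabov \cite{Kassabov}. Grinbaum-Reizis and Oppenheim \cite{GRO} showed that Kassabov's condition, namely that a certain cosine matrix is positive definite, also gives vanishing in higher degrees. Their result has since been extended to other actions \cite{Oppenheim,Marchionna}.

The condition involves only residues of rank two, so one may ask whether the global structure of a building allows it to be weakened. The closest earlier work on this question is due to Caprace, Lou\'e and Thom \cite{CLT}. They proved that, under a local hypothesis, inducing a Hecke module to the building preserves the negative index of its form, and deduced that Hecke modules of Lorentzian signature obstruct property (T). The cosine matrix is the Gram matrix of the geometric Hecke module, so they obtain a converse to the criterion when this matrix is non-degenerate with exactly one negative eigenvalue. In particular, they prove the converse when the matrix is non-degenerate and the diagram has a spherical or affine subdiagram of corank one. In general the cosine matrix can have any number of negative eigenvalues. The geometric module then leads to a symmetric space of higher rank, and an action on such a space is not in itself an obstruction to property (T).

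In this paper we prove the converse with no assumption on the signature or on the diagram. For BN-pair groups, it says that the inequality in \cite[Theorem 1.1]{GRO} is optimal in every single Coxeter type:

\begin{theorem}\label{thm:BN}
Let $G$ be a BN-pair group which is a closed subgroup of the automorphism group of its building $X$. Assume that $X$ has dimension $n\geq 2$, that its $1$-dimensional links are finite, and that every panel has $q+1\geq 3$ chambers. Let $\widetilde\mu$ be the smallest eigenvalue of the matrix $(-\cos(\pi/m_{st}))_{s,t}$ of the Weyl group. The following are equivalent:
\begin{enumerate}
\item $\widetilde\mu>1-\frac{q+1}{2\sqrt q}$.
\item $G$ has property (T).
\item $H^k(X,\pi)=0$ for all $1\leq k\leq n-1$ and all continuous unitary representations $\pi$ of $G$.
\end{enumerate}
\end{theorem}

The same threshold governs the discrete Kac--Moody groups:

\begin{corollary}\label{cor:KM}
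Let $\Lambda$ be a minimal split Kac--Moody group over $\mathbb F_q$ with generalized Cartan matrix $(a_{st})$ of size at least $3$. Let $\rho$ be the spectral radius of the matrix with zero diagonal and off-diagonal entries $\sqrt{a_{st}a_{ts}}$. Then $\Lambda$ has property (T) if and only if $a_{st}a_{ts}\leq 3$ for all $s\neq t$ and $\rho<\sqrt q+1/\sqrt q$.
\end{corollary}

Our general result needs neither a BN-pair nor constant thickness. We fix the following framework (see \cite{AB} for background). The Coxeter system $(W,S)$ has rank $n+1\geq 3$. It is called \emph{$k$-spherical} if every subset of $S$ with at most $k$ elements generates a finite group, and we assume that it is $2$-spherical. We denote by $X$ a thick building of type $(W,S)$ with finite panels, by $\Ch$ its set of chambers and by $\delta$ its Weyl distance. All panels of type $s$ have the same size $q_s+1$, and $q_s=q_t$ when $m_{st}$ is odd. Automorphisms are type preserving. For a unitary representation $\pi$ of a group acting on $X$, $H^*(X,\pi)$ is the cohomology of the equivariant simplicial cochains on $X$ with values in $\pi$.

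\begin{definition}[{\cite[Definition 1.3]{GRO}}]
For $s\neq t$, let $\lambda_{st}$ be the second largest eigenvalue of the simple random walk on a $1$-dimensional link of type $\{s,t\}$. The \emph{cosine matrix} $A=A(X)$ has entries $A_{ss}=1$ and $A_{st}=-\lambda_{st}$.
\end{definition}

These links are generalized polygons, and their spectra are classical (see \cite[Section 7]{Garland}):
\begin{equation}\label{eq:lambda}
\lambda_{st}=0\ \text{ if } m_{st}=2,\qquad
\lambda_{st}^2=\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi/m_{st})}{(q_s+1)(q_t+1)}\ \text{ if } m_{st}\geq3 .
\end{equation}
Following \cite{BS}, $G$ has \emph{property $[T_k]$} if $H^i(G,\pi)=0$ for all $1\leq i\leq k$ and all continuous unitary representations $\pi$.

\begin{theorem}\label{thm:main}
Let $G$ be a closed chamber-transitive subgroup of $\Aut(X)$. The following are equivalent, where $\pi$ ranges over the continuous unitary representations of $G$:
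\begin{enumerate}
\item $A(X)$ is positive definite.
\item $G$ has property (T).
\item $H^k(X,\pi)=0$ for all $\pi$ and all $1\leq k\leq n-1$.
\item $H^{n-1}(X,\pi)=0$ for all $\pi$.
\end{enumerate}
Moreover, for each $k\geq1$, $G$ has property $[T_k]$ if and only if $A(X)$ is positive definite and $(W,S)$ is $(k+1)$-spherical.
\end{theorem}

The vanishing statements here are those of \cite[Theorem 1.6]{GRO}; our contribution is their converses. These rest on a result in which no group is assumed.

\begin{theorem}\label{thm:hyp}
If $A(X)$ is not positive definite, then there is a map $\Phi$ from $\Ch$ to a real hyperbolic space (possibly of infinite dimension) such that $\Phi(\Ch)$ is unbounded and $\dist(\Phi(c),\Phi(d))$ depends only on $\delta(c,d)$. Consequently, a topological group acting on $X$ with open chamber stabilizers and finitely many orbits of chambers does not have property (T).
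\end{theorem}

\begin{remark}
When $A(X)$ is not positive definite, we produce non-zero classes in $H^1(G,\cdot)$ and in $H^{n-1}(X,\cdot)$. We do not determine in which other degrees cohomology appears. We also claim no converse for the more general complexes allowed in \cite{GRO}.
\end{remark}

\paragraph*{Idea of the proof.} As in \cite{CLT}, we look for a Lorentzian Hecke module, but the geometric module will no longer do. The new ingredient is a way to \emph{cut} any set of edges of the Coxeter diagram in the geometric module. Making two roots orthogonal destroys their braid relation. We repair it by attaching to each root a positive definite ``tail'', built from an orbit of $W$ that need not lie in the Tits cone. With all edges cut, the module is positive definite, and with no edge cut it is the geometric module. Restoring one edge creates at most one non-positive direction, so some intermediate module has exactly one.

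\paragraph*{Structure of this paper.} Section \ref{sec:glue} constructs the Lorentzian module. Section \ref{sec:kernel} transfers it to the building and proves Theorem \ref{thm:hyp}. Section \ref{sec:coh} contains the applications to cohomology and to Kac--Moody groups. The appendix proves the version of the positivity theorem of \cite{CLT} that we use.

\section{Gluing Theorem for Hecke modules}\label{sec:glue}

No building is needed in this section. The $q_s>1$ may be any real numbers with $q_s=q_t$ for odd $m_{st}$, and $A$ is defined by \eqref{eq:lambda}. Note that
\begin{equation}\label{eq:bounds}
\frac1{(q_s+1)(q_t+1)}<\lambda_{st}^2<1\qquad\text{if } m_{st}\geq 3.
\end{equation}
The left inequality holds because $q_s+q_t-\sqrt{q_sq_t}\geq\sqrt{q_sq_t}>1$.

The real Hecke algebra $\He$ has generators $T_s$ $(s\in S)$, subject to the braid relations and to $(T_s-1)(T_s+q_s^{-1})=0$. It has a basis $(T_w)_{w\in W}$ and an involution $T_w^*=T_{w^{-1}}$, and
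\begin{equation}\label{eq:mult}
T_sT_w=\begin{cases}T_{sw}&\ell(sw)>\ell(w),\\ q_s^{-1}T_{sw}+(1-q_s^{-1})T_w&\ell(sw)<\ell(w).\end{cases}
\end{equation}
We write $\He_J$ for the subalgebra generated by the $T_s$ with $s\in J$, and $q_w$ for the product of the $q_s$ along a reduced word for $w$. Define idempotents $Q_s$ by
$$T_s=1-(1+q_s^{-1})Q_s .$$
We say that two idempotent operators \emph{satisfy the $(r,t)$-relation} if, taken as $Q_r$ and $Q_t$, they give operators $T_r,T_t$ obeying the braid relation of length $m_{rt}$. Two zero operators always satisfy it.

\begin{definition}
A \emph{locally positive module} is an $\He$-module $V$ with a symmetric bilinear form $\langle\cdot,\cdot\rangle$ such that every $Q_s$ is self-adjoint and the form is positive definite on every $Q_sV$. It is \emph{unitary} if $V$ is a Hilbert space. It is \emph{Lorentzian} if $V=\R\xi\oplus V_+$ is an orthogonal sum with $\langle\xi,\xi\rangle=-1$ and $V_+$ a Hilbert space, and the $Q_s$ are continuous. A vector is \emph{invariant} if all the $Q_s$ annihilate it.
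\end{definition}

\begin{theorem}[Gluing Theorem]\label{thm:glue}
If $A$ is not positive definite, then there is a Lorentzian module with no invariant vector $v$ satisfying $\langle v,v\rangle<0$.
\end{theorem}

We begin with two sources of pairs satisfying the $(r,t)$-relation. The first is the classical representation theory of $\He_{\{r,t\}}$ (\cite{CIK}, \cite[Theorem 8.3.1]{GP}). Its irreducible modules have dimension $1$ or $2$. Those of dimension $2$ are the pairs of rank one idempotents in a plane with
\begin{equation}\label{eq:dihedral}
\operatorname{trace}(Q_rQ_t)=\frac{q_r+q_t+2\sqrt{q_rq_t}\cos(2\pi j/m_{rt})}{(q_r+1)(q_t+1)},\qquad 1\leq j<m_{rt}/2 .
\end{equation}
Taking $j=1$ (the case $m_{rt}=2$ is trivial) gives:

\begin{lemma}\label{lem:plane}
If $y_r,y_t$ are unit vectors in a Euclidean plane with $\langle y_r,y_t\rangle=-\lambda_{rt}$, then the orthogonal projections on $\R y_r$ and $\R y_t$ satisfy the $(r,t)$-relation.
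\end{lemma}

The second source is a deformation of permutation representations, of the kind studied by Rains and Vazirani \cite{RV}. An \emph{$S$-graph} is a graph with oriented edges labelled by $S$, in which each vertex lies on at most one edge of each label. To an $r$-edge from $a$ to $b$ we attach the unit vector
\begin{equation}\label{eq:edge}
\frac{\sqrt{q_r}\,\one_a-\one_b}{\sqrt{q_r+1}}
\end{equation}
in the real $\ell^2$-space of the vertices. The \emph{$r$-projection} of the graph is the orthogonal projection on the closed span of the vectors of all $r$-edges.

Let $W$ act on $\R^S$ by the dual of its geometric representation:
$$(r\mu)_t=\mu_t+2\cos(\pi/m_{rt})\,\mu_r .$$
Thus $(r\mu)_r=-\mu_r$, and $r$ fixes $\mu$ exactly when $\mu_r=0$. We make $\R^S$ an $S$-graph by drawing an $r$-edge from $\mu$ to $r\mu$ whenever $\mu_r>0$.

\begin{lemma}\label{lem:orbit}
Let $C\subseteq\R^S$ be an orbit of $W_{\{r,t\}}$, with its $r$-edges and $t$-edges. The $r$-projection and the $t$-projection on $\ell^2(C)$ satisfy the $(r,t)$-relation.
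\end{lemma}

\begin{proof}
Since $W_{\{r,t\}}$ is finite, $C$ contains a point $\mu$ with $\mu_r,\mu_t\geq0$. Its stabilizer in $W_{\{r,t\}}$ is $W_J$, where $J=\{x\in\{r,t\}:\mu_x=0\}$. Let $w\in W_{\{r,t\}}$ be of minimal length in $wW_J$, and put $b_w=q_w^{-1/2}\one_{w\mu}$. For $x\in\{r,t\}$, the number $(w\mu)_x$ is zero if $xwW_J=wW_J$. Otherwise it has the sign of $\ell(xw)-\ell(w)$. Taking the $x$-projection as $Q_x$, we get from \eqref{eq:edge}
$$T_xb_w=\begin{cases}b_{xw}&(w\mu)_x>0,\\ b_w&(w\mu)_x=0,\\ q_x^{-1}b_{xw}+(1-q_x^{-1})b_w&(w\mu)_x<0.\end{cases}$$
This is the action of $T_x$ on the basis $T_w\otimes1$ of the module $\He_{\{r,t\}}\otimes_{\He_J}\R$ induced from the trivial module.
\end{proof}

The next lemma constructs the tails. The set $\beta$ will consist of the neighbors of $s$ from which $s$ has been cut.

\begin{lemma}\label{lem:tail}
Let $s\in S$ and $\beta\subseteq S\setminus\{s\}$. There are a real Hilbert space $N$, orthogonal projections $R_r$ $(r\in S)$ on $N$ and a vector $u\in N$ with the following properties.
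\begin{enumerate}
\item[(a)] $\bigcap_r\ker R_r=0$.
\item[(b)] $\|u\|^2\leq 1/(q_s+1)$, and $R_ru=0$ for all $r\notin\beta$ (in particular, for $r=s$).
\item[(c)] $R_r,R_t$ satisfy the $(r,t)$-relation, unless one of $r,t$ is $s$ and the other lies in $\beta$.
\item[(d)] Form the orthogonal sum $\widehat N=\R e\oplus N$ with $\|e\|^2=1-\|u\|^2$. Put $y=e+u$ and $R_re=0$ for all $r$. Then for every $t\in\beta$, the projections $R_s+\langle\cdot,y\rangle y$ and $R_t$ on $\widehat N$ satisfy the $(s,t)$-relation.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\nu\in\R^S$ by $\nu_s=-1$, $\nu_t=2\cos(\pi/m_{st})$ for $t\in\beta$, and $\nu_t=0$ otherwise. Put $\eta=s\nu$. There is an $s$-edge from $\eta$ to $\nu$, and
\begin{equation}\label{eq:ends}
\eta_t=0\ \text{ for } t\in\beta,\qquad \nu_t=0\ \text{ for } t\notin\beta\cup\{s\}.
\end{equation}
Take copies $W\nu\times\{i\}$, $i=0,1,2,\dots$, of the $S$-graph $W\nu$, and one more vertex $(\eta,-1)$. For each $i\geq0$, replace the $s$-edge from $(\eta,i)$ to $(\nu,i)$ by an $s$-edge from $(\eta,i-1)$ to $(\nu,i)$. Call the resulting $S$-graph $\widehat\Omega$. Let $y$ be the vector of the edge from $(\eta,-1)$ to $(\nu,0)$, and let $\Omega$ be $\widehat\Omega$ with this one edge deleted.

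Let $R_r$ be the $r$-projection of $\Omega$, let $N$ be the closed span of the ranges of all the $R_r$, let $u$ be the orthogonal projection of $y$ on $N$, and put $e=y-u$. Then (a) holds. The vertex $(\eta,-1)$ is isolated in $\Omega$, so $u$ is also the projection of $-\one_{(\nu,0)}/\sqrt{q_s+1}$. By \eqref{eq:ends}, all edges of $\Omega$ at $(\nu,0)$ have labels in $\beta$. This gives (b).

For (c) and (d), keep only the edges with two given labels. By Lemma \ref{lem:orbit}, it suffices to show that each connected component is an isolated vertex or a copy of an orbit of the corresponding dihedral group. The relation then holds on the whole $\ell^2$-space, and so on its invariant subspaces $N$ and $\R e\oplus N$, respectively.

If neither label is $s$, this is clear. Suppose the labels are $s$ and $t$. Only the $W_{\{s,t\}}$-orbit $C$ containing $\eta$ and $\nu$ is affected by the rewiring.

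If $t\notin\beta$, then $\nu$ lies on no $t$-edge, by \eqref{eq:ends}. The components of $\Omega$ over $C$ are the isolated vertices $(\eta,-1)$ and $(\nu,0)$, and the copies
$$\big((C\setminus\{\nu\})\times\{i\}\big)\cup\{(\nu,i+1)\},\qquad i\geq0,$$
of $C$. This proves (c).

If $t\in\beta$, then $\eta$ lies on no $t$-edge. The components of $\widehat\Omega$ over $C$ are the copies
$$\{(\eta,i-1)\}\cup\big((C\setminus\{\eta\})\times\{i\}\big),\qquad i\geq0,$$
of $C$. The $s$-projection of $\widehat\Omega$ is $R_s+\langle\cdot,y\rangle y$ and its $t$-projection is $R_t$. This proves (d).
\end{proof}

Fix one such tail for each pair $(s,\beta)$, taking $N=0$ when $\beta=\emptyset$. Let $\Gamma$ be the set of edges of the Coxeter diagram, that is, of pairs $\{s,t\}$ with $m_{st}\geq3$. Given $F\subseteq\Gamma$, put $\beta_s=\{t:\{s,t\}\in\Gamma\setminus F\}$, and let $(N_s,R^s_r,u_s)$ be the tail of $(s,\beta_s)$. Define a symmetric matrix $A_F$ by
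$$(A_F)_{st}=\begin{cases}1-\|u_s\|^2&s=t,\\-\lambda_{st}&\{s,t\}\in F,\\0&\text{otherwise.}\end{cases}$$

\begin{proposition}\label{prop:module}
Let $L$ be a finite-dimensional real space with a symmetric bilinear form, and let $e_s\in L$ $(s\in S)$ have Gram matrix $A_F$. On the orthogonal sum $V=L\oplus\bigoplus_sN_s$ define
$$y_r=e_r+u_r,\qquad R_r=0\oplus\bigoplus_sR_r^s,\qquad Q_r=\langle\cdot,y_r\rangle y_r+R_r .$$
These operators make $V$ a locally positive module. Its invariant vectors are the vectors of $L$ orthogonal to all the $e_s$.
\end{proposition}

\begin{proof}
We have $\langle y_r,y_r\rangle=1$, and $R_ry_r=0$ by Lemma \ref{lem:tail}(b). So $Q_r$ is a self-adjoint idempotent whose range is the orthogonal sum $\R y_r\oplus R_rV$, which is positive definite. Also, $Q_rv=0$ if and only if $R_rv=0$ and $\langle v,y_r\rangle=0$. With (a), this identifies the invariant vectors. It remains to check the $(r,t)$-relation for $r\neq t$.

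Suppose first that $\{r,t\}\in\Gamma\setminus F$, so that $t\in\beta_r$ and $r\in\beta_t$. The vectors $e_r,e_t$ are orthogonal and of positive norm. Let $L'$ be their orthogonal complement in $L$. Then
$$V=(\R e_r\oplus N_r)\oplus(\R e_t\oplus N_t)\oplus\bigoplus_{s\neq r,t}N_s\oplus L'$$
is an orthogonal decomposition preserved by $Q_r$ and $Q_t$. The relation holds on the first two summands by (d) and on each remaining $N_s$ by (c). Both operators vanish on $L'$.

Otherwise $t\notin\beta_r$ and $r\notin\beta_t$. By (c), $R_r$ and $R_t$ satisfy the relation on all of $V$, and by (b) they both vanish on the span $P$ of $y_r$ and $y_t$. Since $\langle y_r,y_t\rangle=-\lambda_{rt}$, $P$ is a Euclidean plane and $V=P\oplus P^\perp$. On $P$ the relation for $Q_r,Q_t$ is Lemma \ref{lem:plane}. On $P^\perp$ we have $Q_r=R_r$ and $Q_t=R_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
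The matrix $A_\emptyset$ is diagonal and positive definite, while $A_\Gamma=A$ is not positive definite. Adding the edges one at a time, we find $F'$ and $F=F'\cup\{\{s,t\}\}$ such that $A_{F'}$ is positive definite and $A_F$ is not. Only the tails at $s$ and $t$ change in this step. Hence $A_F-A_{F'}$ vanishes outside the $\{s,t\}$ block, where it equals
$$\begin{pmatrix}d_s&-\lambda_{st}\\-\lambda_{st}&d_t\end{pmatrix},\qquad |d_s|\leq\frac1{q_s+1},\quad |d_t|\leq\frac1{q_t+1}.$$
By \eqref{eq:bounds} this block has negative determinant, so it is positive on some line. Therefore $A_F-A_{F'}$ is positive semidefinite on a hyperplane of $\R^S$, and $A_F$ is positive definite on that hyperplane. This leaves two cases.

If $A_F$ has signature $(n,1)$, take $L=(\R^S,A_F)$ with its standard basis $(e_s)$. The module of Proposition \ref{prop:module} is Lorentzian and has no non-zero invariant vector.

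If $A_F$ is positive semidefinite with one-dimensional kernel, take $L$ of signature $(n+1,1)$ and a non-zero isotropic vector $z\in L$. The hyperplane $z^\perp$ is isometric to $(\R^S,A_F)$, so it has a basis $(e_s)$ with Gram matrix $A_F$. The resulting module is Lorentzian, and its invariant vectors form the isotropic line $\R z$.
\end{proof}

\begin{corollary}\label{cor:unbounded}
In a module $V=\R\xi\oplus V_+$ as in Theorem \ref{thm:glue}, the function $\kappa(w)=-\langle\xi,T_w\xi\rangle$ is at least $1$ and is unbounded on $W$.
\end{corollary}

\begin{proof}
For $v\in V$ and $0\leq\theta\leq2$,
\begin{equation}\label{eq:contract}
\langle v-\theta Q_sv,v-\theta Q_sv\rangle=\langle v,v\rangle-\theta(2-\theta)\langle Q_sv,Q_sv\rangle\leq\langle v,v\rangle .
\end{equation}
Letting $\theta$ run from $0$ to $1+q_s^{-1}$, we see that $T_s$ maps the component of $\{v:\langle v,v\rangle\leq-1\}$ containing $\xi$ into itself. So $T_w\xi=\kappa(w)\xi+v_w$, with $\kappa(w)\geq1$, $v_w\in V_+$ and $\|v_w\|^2\leq\kappa(w)^2-1$.

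Suppose that $\kappa$ is bounded. Then the closed convex hull $Z$ of the vectors $T_w\xi$ is weakly compact. By \eqref{eq:mult}, $Z$ is mapped into itself by $T_s$, and hence by $1-Q_s=(1+q_sT_s)/(q_s+1)$. The function $v\mapsto\langle v,v\rangle$ is weakly lower semicontinuous, because its negative part has rank one. So it attains a minimum on $Z$ at some $v$, and $\langle v,v\rangle\leq-1$. By minimality and \eqref{eq:contract} with $\theta=1$, we get $Q_sv=0$ for all $s$, a contradiction.
\end{proof}

\section{From Hecke modules to buildings}\label{sec:kernel}

We return to the building $X$ and fix a chamber $c_0$. The algebra $\He$ acts on functions on $\Ch$ by
\begin{equation}\label{eq:average}
(T_wf)(c)=q_w^{-1}\sum_{d:\ \delta(c,d)=w}f(d)
\end{equation}
(see \cite{Parkinson}), and $1-Q_s$ acts by averaging over $s$-panels. The following statement is a variant of the main theorem of \cite{CLT}. It is proved in the appendix.

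\begin{theorem}\label{thm:positive}
Let $V$ be a locally positive module and $(v_c)_{c\in\Ch}$ a finitely supported family in $V$. Put $v=\sum_cT_{\delta(c_0,c)}v_c$. Then
$$\sum_{c,d}\langle v_c,T_{\delta(c,d)}v_d\rangle\geq\langle v,v\rangle .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Take $V$, $\xi$ and $\kappa$ from Corollary \ref{cor:unbounded}. Put $K(c,d)=\kappa(\delta(c,d))$ and $K_c=K(c_0,c)$. The kernel $K$ is symmetric and equals $1$ on the diagonal. Apply Theorem \ref{thm:positive} to $v_c=f(c)\xi$, where $f$ is real and finitely supported. As $\langle v,v\rangle\geq-\langle v,\xi\rangle^2$, we obtain
$$-\sum_{c,d}f(c)f(d)K(c,d)\geq-\Big(\sum_cf(c)K_c\Big)^2 .$$
So there are vectors $p_c$ in a real Hilbert space with $K_cK_d-K(c,d)=\langle p_c,p_d\rangle$. The points $\Phi(c)=(K_c,p_c)$ lie on the hyperboloid $\{(x,p):x>0,\ x^2-\|p\|^2=1\}$, and
$$\cosh\dist(\Phi(c),\Phi(d))=K(c,d).$$
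This proves the first assertion.

The second follows by a classical argument (cf.\ \cite{FH}). The kernel $k(c,d)=\langle p_c,p_d\rangle/(K_cK_d)$ is positive semidefinite with $|k|<1$, and
$$\log K(c,d)=\log K_c+\log K_d-\sum_{j\geq1}\frac{k(c,d)^j}{j}.$$
Hence $\log K$ is conditionally of negative type. For a group $G$ as in the statement, $g\mapsto\log K(c_0,gc_0)$ is therefore a continuous function conditionally of negative type. It is unbounded, because $\Phi$ is Lipschitz for the gallery distance and every chamber is within bounded distance of $Gc_0$. So $G$ does not have property (T) \cite[Theorems 2.10.4 and 2.12.4]{BHV}.
\end{proof}

From now on $G$ is a closed chamber-transitive subgroup of $\Aut(X)$. The stabilizer $B$ of $c_0$ and the stabilizer $G_s$ of its $s$-panel are compact and open, and the $G_s$ generate $G$. Let $(\pi,\hh)$ be a continuous orthogonal or unitary representation; in the second case we use the real part of the inner product. Evaluation at $c_0$ identifies the equivariant maps $\Ch\to\hh$ with the space $\hh^B$ of $B$-fixed vectors. So \eqref{eq:average} makes $\hh^B$ an $\He$-module. As $G_s$ is transitive on its panel, $1-Q_s$ is the orthogonal projection on $\hh^{G_s}$, and the module is unitary. Conversely, as in \cite{CLT}:

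\begin{lemma}\label{lem:realize}
Every unitary module $V$ is an orthogonal direct summand of the module $\hh^B$ of some continuous unitary representation $(\pi,\hh)$ of $G$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:positive}, there are a real Hilbert space $\hh$ and isometries $\iota_c:V\to\hh$, whose images span a dense subspace, such that $\langle\iota_cv,\iota_dv'\rangle=\langle v,T_{\delta(c,d)}v'\rangle$. The rule $\pi(g)\iota_c=\iota_{gc}$ defines a continuous orthogonal representation, and $\iota_{c_0}V\subseteq\hh^B$. Let $a$ be the average of $\iota_cv$ over the $s$-panel of $c_0$, and let $b=\iota_{c_0}(1-Q_s)v$. Each of $\langle a,a\rangle$, $\langle a,b\rangle$, $\langle b,b\rangle$ equals $\|(1-Q_s)v\|^2$, so $a=b$. Thus $\iota_{c_0}$ is a map of modules, and the orthogonal complement of its image is a submodule. Now complexify $\pi$.
\end{proof}

\section{Non-vanishing of cohomology for groups acting on buildings}\label{sec:coh}

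We first move the failure of property (T) to degree $n-1$. The proof combines the usual rescaling argument for harmonic cocycles (cf.\ \cite{Shalom}) with the Iwahori--Matsumoto involution.

\begin{proposition}\label{prop:top}
If $G$ does not have property (T), then $H^{n-1}(X,\pi)\neq0$ for some continuous unitary representation $\pi$.
\end{proposition}

\begin{proof}
Take a representation with almost invariant vectors and no non-zero invariant vector, and let $V_0$ be its module of $B$-fixed vectors. The positive operator $\Delta=\sum_sQ_s$ on $V_0$ is injective and has $0$ in its spectrum. Choose positive numbers $\varepsilon_j\to0$ and unit vectors $\xi_j$ in the spectral subspace of $\Delta$ for $[\varepsilon_j/2,\varepsilon_j]$. Put $v_{s,j}=Q_s\xi_j/\langle\Delta\xi_j,\xi_j\rangle^{1/2}$. Then $\sum_s\|v_{s,j}\|^2=1$ and $\|\sum_sv_{s,j}\|\leq\sqrt{2\varepsilon_j}$. In a Hilbert space ultrapower $V$ of $V_0$, which is again a unitary module, we obtain vectors
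$$v_s\in Q_sV,\qquad\sum_s\|v_s\|^2=1,\qquad\sum_sv_s=0 .$$
Let $Q_{st}\in\He_{\{s,t\}}$ be the central idempotent of the character $Q_s,Q_t\mapsto1$. It acts as the orthogonal projection on $Q_sV\cap Q_tV$. Since $Q_{st}Q_s=Q_{st}Q_t$, we have $Q_{st}v_s=Q_{st}v_t$. That is,
\begin{equation}\label{eq:harmonic}
v_s-v_t\perp Q_sV\cap Q_tV .
\end{equation}

The assignment $T_s\mapsto-q_s^{-1}T_s^{-1}$ defines an automorphism of $\He$ that exchanges $Q_s$ and $1-Q_s$. Twist $V$ by it and apply Lemma \ref{lem:realize}. We get $(\pi,\hh)$ with $V\subseteq\hh^B$, such that the orthogonal projection on $\hh^{G_s}$ preserves $V$ and restricts there to the original $Q_s$.

With suitable orientations, the equivariant cochain complex in degrees $n-2$, $n-1$, $n$ is
$$\bigoplus_{\{s,t\}}\hh^{G_s}\cap\hh^{G_t}\longrightarrow\bigoplus_s\hh^{G_s}\longrightarrow\hh^B .$$
The second map is the sum. The first sends $z$ in the $\{s,t\}$ summand to the family with entries $z$ and $-z$ in places $s$ and $t$. So $(v_s)_s$ is a non-zero cocycle. The projection to $V$ of any $z\in\hh^{G_s}\cap\hh^{G_t}$ lies in $Q_sV\cap Q_tV$. By \eqref{eq:harmonic}, the cocycle is therefore orthogonal to all coboundaries.
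\end{proof}

We now recall the positive results. For $I\subseteq S$ put
$$\hh_I=\hh^B\cap\bigcap_{s\notin I}\hh^{G_s},\qquad\hh^I=\hh_I\cap\bigcap_{J\subsetneq I}\hh_J^\perp .$$
Let $D_I$ be the union of the mirrors of types $s\in I$ in the Davis chamber. By the nerve lemma, $D_I$ is homotopy equivalent to the simplicial complex of spherical subsets of $I$.

\begin{theorem}[{\cite[Theorems 1.6 and 3.9]{GRO}, building on \cite{DJ}}]\label{thm:GRO}
Suppose that $A(X)$ is positive definite, and let $(\pi,\hh)$ be a continuous unitary representation of $G$. Then $H^k(X,\pi)=0$ for $1\leq k\leq n-1$. If $(W,S)$ is $(k+1)$-spherical for such a $k$, then $H^i(G,\pi)=0$ for $1\leq i\leq k$. In all degrees,
$$H^i(G,\pi)=\bigoplus_{I\subseteq S}\widetilde H^{i-1}(D_I;\hh^I).$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:GRO} gives $1\Rightarrow3$. It also gives $1\Rightarrow2$, since $[T_1]$ is equivalent to property (T) by the Delorme--Guichardet theorem. The implication $3\Rightarrow4$ is trivial, $4\Rightarrow2$ is Proposition \ref{prop:top}, and $2\Rightarrow1$ is Theorem \ref{thm:hyp}.

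If $A(X)$ is positive definite and $(W,S)$ is $(k+1)$-spherical, then $G$ has $[T_k]$. For $k\leq n-1$ this is Theorem \ref{thm:GRO}, and for $k\geq n$ the group $G$ is compact.

Conversely, suppose that $G$ has $[T_k]$. Then it has property (T), so $A=A(X)$ is positive definite. Let $I$ be a minimal non-spherical subset of $S$, with $|I|=j+1$. We must show that $j>k$. The space $D_I$ is homotopy equivalent to a $(j-1)$-sphere. So, by Theorem \ref{thm:GRO}, it suffices to find $\pi$ with $\hh^I\neq0$, as then $H^j(G,\pi)\neq0$.

Let $E=(\R^S,A)$ be the unitary module given by Proposition \ref{prop:module} for $F=\Gamma$. The operators $\bigwedge^{j+1}T_s$ are self-adjoint and obey the braid relations. Their eigenvalues lie in $\{1,-q_s^{-1}\}$, because $Q_s$ has rank one on $E$. So $V=\bigwedge^{j+1}E$ is a unitary module. The vectors of $V$ fixed by all $T_s$ with $s\notin J$ form the space $\bigwedge^{j+1}\big(\bigcap_{s\notin J}e_s^\perp\big)$, of dimension $\binom{|J|}{j+1}$. This space is a line for $J=I$ and is zero for $J\subsetneq I$. In the representation given by Lemma \ref{lem:realize}, that line lies in $\hh^I$.
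\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BN}]
When $q_s=q$ for all $s$, \eqref{eq:lambda} reads
\begin{equation}\label{eq:constant}
\lambda_{st}=\frac{2\sqrt q}{q+1}\cos(\pi/m_{st}).
\end{equation}
The smallest eigenvalue of $A(X)$ is then $1-\frac{2\sqrt q}{q+1}(1-\widetilde\mu)$, and Theorem \ref{thm:main} applies.
\end{proof}

To treat discrete Kac--Moody groups, we need to know that they are lattices whenever the criterion holds.

\begin{lemma}\label{lem:growth}
If $q_s=q$ for all $s$ and $A$ is positive definite, then $\sum_{w\in W}q^{-\ell(w)}<\infty$.
\end{lemma}

\begin{proof}
Identify $W$ with the orbit of $(1,\dots,1)\in\R^S$. This $S$-graph has an $s$-edge from $w$ to $sw$ whenever $\ell(sw)>\ell(w)$. For $p\in[q,\infty)$, let $R_s(p)$ be its $s$-projection, formed with the parameter $p$ in place of $q_s$. It depends norm-continuously on $p$ and has a norm limit $R_s(\infty)$, which fixes $\one_1$. Put $P_s=1-R_s(p)$ and $D(p)=\sum_sP_s$.

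For finite $p$, Lemma \ref{lem:orbit} makes $\ell^2(W)$ a unitary module with parameter $p$. Decompose it into irreducible $\He_{\{s,t\}}$-modules. On a one-dimensional summand, $\langle P_sv,P_tv\rangle\geq0$. On a two-dimensional summand, \eqref{eq:dihedral} shows that the ranges of $P_s$ and $P_t$ meet at an angle with cosine at most $\frac{2\sqrt p}{p+1}\cos(\pi/m_{st})\leq\lambda_{st}$. Hence $\langle P_sv,P_tv\rangle\geq-\lambda_{st}\|P_sv\|\|P_tv\|$ for all $v$. If $\alpha>0$ is the smallest eigenvalue of $A$, it follows that
$$\|D(p)v\|^2\geq\alpha\sum_s\|P_sv\|^2=\alpha\langle D(p)v,v\rangle .$$
So the spectrum of $D(p)$ misses $(0,\alpha)$ for all $p\in[q,\infty]$, and the projection on $\ker D(p)$ is norm-continuous in $p$. It is non-zero at $p=\infty$, and therefore at $p=q$. A non-zero $f\in\ker D(q)$ satisfies $f(sw)=-f(w)/\sqrt q$ whenever $\ell(sw)>\ell(w)$. Thus $\sum_wq^{-\ell(w)}=\|f\|^2/f(1)^2<\infty$.
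\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KM}]
The group $\Lambda$ acts chamber-transitively on two buildings $X_\pm$ of thickness $q+1$. If $a_{st}a_{ts}\geq4$ for some $s\neq t$, then $m_{st}=\infty$. In that case it is well known that $\Lambda$ acts on a tree without a fixed point, and so fails property (T) (see \cite[Section 2]{DJ}).

Otherwise $2\cos(\pi/m_{st})=\sqrt{a_{st}a_{ts}}$. By \eqref{eq:constant}, $A(X_\pm)$ is positive definite exactly when $\rho<\sqrt q+1/\sqrt q$. If this inequality fails, apply Theorem \ref{thm:hyp}. If it holds, the closures $G_\pm$ of $\Lambda$ in $\Aut(X_\pm)$ have property (T). The map $\Lambda\to G_+\times G_-$ has finite kernel, and its image is a lattice as soon as $\sum_wq^{-\ell(w)}<\infty$ \cite{Remy,CG}. By Lemma \ref{lem:growth}, $\Lambda$ has property (T).
\end{proof}

\begin{example}
Take the simply laced diagram given by a square grid with $N\times N$ vertices, $N\geq2$. Its adjacency eigenvalues are $2\cos\frac{i\pi}{N+1}+2\cos\frac{j\pi}{N+1}$ for $1\leq i,j\leq N$. So the Kac--Moody group over $\mathbb F_q$ has property (T) exactly when $4\cos\frac\pi{N+1}<\sqrt q+1/\sqrt q$. For $q\geq16$ this holds for every $N$, and for $q=13$ it holds precisely for $N\leq11$. For each $q\leq13$, the number of negative eigenvalues of the cosine matrix tends to infinity with $N$.
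\end{example}

\appendix
\section{Positivity of the induced kernel}

Theorem \ref{thm:positive} follows from an identity in $\He$. The idea of exhausting the building by spherical residues, in order of CAT(0) distance, is due to Caprace, Lou\'e and Thom \cite[Section 2]{CLT}. The formulation below needs no automorphisms of the residues.

\begin{proposition}\label{prop:identity}
There are an index set, elements $s_i\in S$, and elements $a_i(c)\in\He$ $(c\in\Ch)$, finitely many of them non-zero for each $c$, such that for all $c,d\in\Ch$,
$$T_{\delta(c,d)}=T_{\delta(c,c_0)}T_{\delta(c_0,d)}+\sum_ia_i(c)\,Q_{s_i}\,a_i(d)^* .$$
\end{proposition}

Given this, the two sides of the inequality in Theorem \ref{thm:positive} differ by $\sum_i\langle Q_{s_i}w_i,Q_{s_i}w_i\rangle\geq0$, where $w_i=\sum_ca_i(c)^*v_c$.

\begin{proof}
\emph{Step 1: an $\He$-valued form.} Let $\R[\Ch]$ be the space of finitely supported functions, with its standard inner product $(\cdot,\cdot)$. Under \eqref{eq:average}, the adjoint of $h\in\He$ is $h^*$. Let $\tr(h)$ be the coefficient of $T_1$ in $h$. Then $\tr(T_v^*T_w)$ equals $q_w^{-1}$ if $v=w$ and $0$ otherwise, so $\tr$ is a positive definite trace. Put
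$$[f,g]=\sum_{c,d}f(c)g(d)T_{\delta(c,d)} .$$
Then $[g,f]=[f,g]^*$, and $[f,g]$ is characterized by $\tr(h^*[f,g])=(f,hg)$ for all $h\in\He$. It follows that $[af,bg]=a[f,g]b^*$ for $a,b\in\He$.

If $f,g$ are supported on a residue $R$ of type $J$, then $[f,g]\in\He_J$, and $[f,g]=0$ if and only if $f\perp\He_Jg$. If $f$ is supported on $R$ and $p=\proj_Rd$, the gate property gives
\begin{equation}\label{eq:gate}
[f,\one_d]=[f,\one_p]\,T_{\delta(p,d)} .
\end{equation}

\emph{Step 2: geometry.} Consider the Davis realization of $X$, which is CAT(0) \cite[Theorem 18.3.1]{Davis}. Each chamber $c$ is realized by a compact set $|c|$, and a bounded set meets finitely many of these. For a point $x$, the set $R_x=\{c:x\in|c|\}$ is a spherical residue; let $J_x$ be its type. Choose $o$ with $R_o=\{c_0\}$. Put $h(c)=\dist(o,|c|)$, and for $x\neq o$ put
$$R_x^-=\{c\in R_x:h(c)<\dist(o,x)\}.$$

We claim that if $y\neq x$, $\dist(o,y)\leq\dist(o,x)$ and $d\in R_y$, then $p=\proj_{R_x}d$ lies in $R_x^-$. An apartment containing $p$ and $d$ contains the geodesic $[x,y]$. In this apartment, no wall through $x$ separates $p$ from $d$. Closed half-apartments are convex, so $[x,y]$ stays on the same closed side as $p$ of every wall through $x$. Hence an initial segment of $[x,y]$ lies in $|p|$. By the CAT(0) inequality, interior points of $[x,y]$ are strictly closer to $o$ than $x$ is. This proves the claim. Taking $y=o$ shows that $R_x^-\neq\emptyset$.

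\emph{Step 3: an orthogonal decomposition.} For $x\neq o$, let $Z_x$ be the orthogonal complement of $\He_{J_x}\R[R_x^-]$ in the finite-dimensional space $\R[R_x]$. By the claim and \eqref{eq:gate}, $[Z_x,\one_{c_0}]=0$, and $[Z_x,Z_y]=0$ whenever $x\neq y$.

Write $Z_x$ as an orthogonal sum of irreducible $\He_{J_x}$-modules. None of them is trivial, since the constant functions on $R_x$ lie in $\He_{J_x}\R[R_x^-]$. So each is generated by a vector $z$ with $Q_sz=z$ for some $s\in J_x$. List these generators, over all $x$, as $z_i$, with $Q_{s_i}z_i=z_i$. Then $[z_i,z_j]=0$ for $i\neq j$.

If $c\neq c_0$ and $x$ is a point of $|c|$ nearest to $o$, then $\one_c\in Z_x+\He_{J_x}\R[R_x^-]$, and every $c'\in R_x^-$ has $h(c')<h(c)$. Induction on $h(c)$ gives a finite expansion
$$\one_c=g_0(c)\one_{c_0}+\sum_ig_i(c)z_i,\qquad g_0(c),\,g_i(c)\in\He .$$
Pairing with $\one_{c_0}$ shows that $g_0(c)=T_{\delta(c,c_0)}$. Therefore
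$$T_{\delta(c,d)}=[\one_c,\one_d]=T_{\delta(c,c_0)}T_{\delta(c_0,d)}+\sum_ig_i(c)\,[z_i,z_i]\,g_i(d)^* .$$

Finally, $b_i=[z_i,z_i]$ is a self-adjoint element of a finite-dimensional algebra $\He_J$. It is positive there, since $\tr(g^*b_ig)=(g^*z_i,g^*z_i)\geq0$ for $g\in\He_J$. So it has a self-adjoint square root $r_i$ that is a polynomial in $b_i$ without constant term. From $Q_{s_i}b_i=b_i$ we get $Q_{s_i}r_i=r_i$, and hence $b_i=r_iQ_{s_i}r_i$. Take $a_i(c)=g_i(c)r_i$.
\end{proof}

\end{document}
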